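\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\rank}{rank}

\title{Near-Optimal Sparsification of Stochastic Matroid Intersection and Weighted Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a stochastic packing problem each element is active independently with probability $p$. A sparsifier picks a small set of elements in advance, and the active part of this set should contain a good solution. Its degree is the size of the set divided by the rank of the problem. For additive objectives, Dughmi, Kalayci and Patel gave sparsifiers of degree $O(1/p)$ with ratio $1/(k+\frac1{k+1})-\eps$ for the intersection of $k$ matroids and $0.536$ for weighted matching. These ratios have since been raised to $(1-\ee^{-k})/k$ and $0.68$.

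First, we obtain ratio $1-\eps$ with degree $O_{k,\eps}(1/p)$ for every $k$ when the matroids are representable over a common field. The result holds for all weighted linear $k$-parity systems, which include hypergraph matching. Second, we show that every weighted graph has a $(1-\eps)$-approximate matching sparsifier of maximum degree $\mathrm{poly}(1/\eps)/p$, which was known only for unweighted graphs. Both results are information theoretic. Third, for $k$ arbitrary matroids we obtain ratio $1/(k+\eps)$ with degree $1/(\eps p)$, the guarantee conjectured by Dughmi, Kalayci and Patel.
\end{abstract}

\section{Introduction}

This paper continues the study of sparsifiers for stochastic packing problems begun by Dughmi, Kalayci and Patel~\cite{DKP}, who generalized the stochastic matching problem of Blum et al.~\cite{Blum}. A downward-closed family of feasible subsets of a weighted ground set $E$ is known. An unknown set $R$ contains each element independently with probability $p$. We must choose $Q\subseteq E$ without seeing $R$, so that the best feasible subset of $Q\cap R$ is in expectation almost as heavy as the best feasible subset of $R$. The \emph{degree} of $Q$ is its expected size divided by the largest size of a feasible set. Any constant ratio requires degree $\Omega(1/p)$~\cite{DKP}.

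For which constraints does this minimum order of degree already give ratio $1-\eps$? The answer is known to be positive for a single matroid~\cite{DKP} and, very recently, for unweighted matching~\cite{Beh}. For weighted matching, and for intersections of two or more matroids, the known ratios at degree polynomial in $1/p$ are bounded away from $1$. Dughmi et al.\ conjectured that for $k$ matroids the ratio $(1-\eps)/k$ is attainable with degree $O(1/p)$, and $(1-\eps)/(k-1)$ with degree $\mathrm{poly}(1/p)$. They also asked whether $1-\eps$ is attainable for weighted matching with degree $\mathrm{poly}(1/p)$.

\subsection*{Results and Techniques}

Our main result, Theorem~\ref{thm:main}, shows that for representable matroids the ratio need not depend on $k$ at all. It gives a $(1-\eps)$-approximate sparsifier of degree $k^{O(k/\eps)}/p$ for every weighted \emph{linear $k$-parity system}. This class contains intersections of $k$ matroids representable over a common field, matchings in hypergraphs with edges of size at most $k$, and linear matroid parity. For unit weights and fixed $k$ the degree is $\tilde O(\eps^{-2(k-1)})/p$, and we show that $\Omega(\eps^{-(k-1)})/p$ is necessary.

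The proof has three steps. Let $J$ be the optimum solution under a consistent tie-breaking rule, and let $m$ be a small fraction of its size. Each $m$-element piece of $J$ is the best active way to complete the rest of $J$. By a Bollob\'as-type inequality for subspaces, few $m$-sets can play this role, however large the ground set is. Next, a set whose $m$-subsets all come from a small family lies in one of few small \emph{containers}. Finally, the optimum inside a fixed container is concentrated, so choosing the container after seeing $R$ is hardly better than choosing it in advance.

For weighted matching in general graphs we reduce the dependence on $\eps$ to a polynomial and bound the \emph{maximum} degree by $O(\eps^{-9}\log^2(2/\eps)/p)$ (Theorem~\ref{thm:matching}). This answers the question of~\cite{DKP}.

For $k$ arbitrary matroids, we show that oversampling in the generic sparsifier of~\cite{DKP} gives ratio $1/(k+\eps)$ with degree $1/(\eps p)$ (Theorem~\ref{thm:general}). This attains the ratio and degree of their first conjecture, although not by the greedy sparsifier they had in mind. Theorem~\ref{thm:main} proves their second conjecture, in a much stronger form, for matroids representable over a common field. We do not settle it for other matroids. We also show that for $k$-extendible systems no ratio above $1/k+p$ is possible, so the exchange property alone cannot yield Theorem~\ref{thm:main}.

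\subsection*{Additional Discussion of Related Work}

For unweighted matching, ratio $1-\eps$ was first obtained by Behnezhad, Derakhshan and Hajiaghayi~\cite{BDH}, and with degree polynomial in $1/p$ by Azarmehr et al.~\cite{ABGR}. Behnezhad~\cite{Beh} reduced the maximum degree to $O(\eps^{-2}/p+\eps^{-3})$ by controlling the covariances between vertices. We do not improve his bound for unweighted graphs. For weighted matching, Derakhshan and Saneian~\cite{DS} obtain $0.68$ with maximum degree $O(1/p)$, and Behnezhad and Derakhshan~\cite{BD} obtain $1-\eps$ with degree super-polynomial in $1/p$.

For $k$ matroids and for hypergraph matching, the contention resolution scheme of MacRury, Nuti and Vondr\'ak~\cite{MNV} can be plugged into the generic sparsifier of~\cite{DKP}. This gives ratio $(1-\ee^{-k})/k$, the best earlier bound we know. Near-optimal sparsifiers for knapsack-type constraints appear in~\cite{DKL}. Table~\ref{tab} collects the comparisons.

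Several of our ingredients have precedents. The closest is the stochastic vertex cover algorithm of van den Brand et al.~\cite{vdB}. They also remove adaptivity by combining concentration with a union bound over few adaptive choices, which they construct from vertex neighborhoods. Our counting lemma is the bound behind representative families~\cite{Lov,FLPS}. The fact that pieces of a first matching are themselves first is also used in recent work on exact algorithms~\cite{ETH}. The amplification in Lemma~\ref{lem:family} goes back to Bollob\'as and Thomason~\cite{BT}, and Goemans and Vondr\'ak~\cite{GV} use such an argument for random spanning trees. Lemma~\ref{lem:container} is an elementary argument in the style of the container method~\cite{BMS,ST}. Other borrowed ideas are credited where they are used.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l||c||c|c|}
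\hline
\textbf{Constraint} & \textbf{Previous ratio} & \textbf{Our ratio} & \textbf{Our degree}\\
\hline\hline
General matching & $0.68$ \cite{DS} & $1-\eps$ & $\tilde O(\eps^{-9})/p$\\ \hline
Two representable matroids & $0.432$ \cite{DKP,MNV} & $1-\eps$ & $2^{O(1/\eps)}/p$\\ \hline
$k$ representable matroids & $(1-\ee^{-k})/k$ \cite{DKP,MNV} & $1-\eps$ & $k^{O(k/\eps)}/p$\\ \hline
$k$-hypergraph matching & $(1-\ee^{-k})/k$ \cite{DKP,MNV} & $1-\eps$ & $k^{O(k/\eps)}/p$\\ \hline
$k$ arbitrary matroids & $(1-\ee^{-k})/k$ \cite{DKP,MNV} & $1/(k+\eps)$ & $1/(\eps p)$\\ \hline
\end{tabular}
\caption{Sparsifiers for weighted additive objectives. Previous ratios are the best we know at degree polynomial in $1/p$. ``Representable'' means over a common field.}\label{tab}
\end{table}

\section{Preliminaries}

\subsection{Linear Parity Systems}

\begin{definition}
A \emph{linear $k$-parity system} assigns to each element $e$ of a finite set $E$ a $k$-dimensional subspace $U_e$ of a common vector space. A set $S\subseteq E$ is \emph{feasible} if $U_S=\sum_{e\in S}U_e$ has dimension $k|S|$.
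\end{definition}

Given $k$ matroids represented over one field, delete every element that is a loop in one of them. In the direct sum of the $k$ representation spaces, let $U_e$ be spanned by the $k$ vectors representing $e$. The feasible sets are then the common independent sets. This covers any combination of graphic, cographic, laminar and transversal matroids, since all are representable over $\mathbb R$.

Given a hypergraph with edges of size at most $k$, pad each edge to size $k$ with new vertices and let $U_e$ be spanned by the unit vectors of its vertices. The feasible sets are then the matchings. A direct sum of copies of a linear $k$-parity system is again such a system.

We say that $T$ \emph{fits} $B$ if $T\cap B=\emptyset$ and $T\cup B$ is feasible. For feasible $T$ and $B$, this is equivalent to $U_T\cap U_B=0$.

\begin{lemma}\label{lem:exchange}
If $I$ and $I'$ are disjoint feasible sets, there is $X\subseteq I$ with $|X|\le k|I'|$ such that $I'$ fits $I\setminus X$.
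\end{lemma}
\begin{proof}
Fix a basis of each $U_e$. The $k|I'|$ basis vectors from $I'$ are independent. They can be extended, keeping independence, by all but at most $k|I'|$ of the basis vectors from $I$. Let $X$ consist of the elements that own an omitted vector.
\end{proof}

\subsection{Two Inequalities}

The first inequality is the skew form of Lov\'asz's two-families theorem~\cite{Lov,Fra}. We recall its proof.

\begin{theorem}\label{thm:skew}
Let $X_1,\dots,X_N$ be subspaces of dimension $a$, and $Y_1,\dots,Y_N$ subspaces of dimension at most $b$, over any field $\mathbb F$. Suppose $X_i\cap Y_i=0$ for all $i$, and $X_i\cap Y_j\ne0$ for all $i<j$. Then $N\le\binom{a+b}{a}$.
\end{theorem}
\begin{proof}
Extend scalars so that $\mathbb F$ is infinite, and apply a linear map to $\mathbb F^{a+b}$ that is injective on each $X_i+Y_i$. The hypotheses are preserved. Let $x_i$ and $y_i$ be the wedge products of bases of $X_i$ and $Y_i$. Then $x_j\wedge y_j\neq0$, and $x_i\wedge y_j=0$ for $i<j$. If $\sum_i c_ix_i=0$ and $j$ is the largest index with $c_j\ne0$, wedging with $y_j$ gives a contradiction. So the $x_i$ are linearly independent in $\bigwedge^a\mathbb F^{a+b}$.
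\end{proof}

The second is the concentration inequality for self-bounding functions.

\begin{theorem}[\cite{BLM}]\label{thm:blm}
Let $Z\ge0$ be a function of finitely many independent random variables. Suppose there are functions $Z_i$, not depending on the $i$th variable, with $0\le Z-Z_i\le1$ and $\sum_i(Z-Z_i)\le Z$. Then $\E[\ee^{\gamma Z}]\le\exp((\ee^\gamma-1)\E[Z])$ for all $\gamma\geq0$.
\end{theorem}

\section{Problem Definition}

We use the model of~\cite{DKP}. An instance consists of a downward-closed family $\I\subseteq2^E$ of feasible sets, weights $w_e\ge0$, and a probability $p\in(0,1]$. Its \emph{rank} is $r=\max_{I\in\I}|I|$. The \emph{active set} $R$ contains each element independently with probability $p$. We write
\[
w(S)=\sum_{e\in S}w_e,\qquad \opt(A)=\max\{w(I):I\subseteq A,\ I\in\I\},\qquad \OPT=\E[\opt(R)].
\]
A \emph{sparsifier} is a possibly random set $Q\subseteq E$ that is independent of $R$. It is \emph{$\alpha$-approximate} if $\E[\opt(Q\cap R)]\ge\alpha\OPT$, and it has \emph{degree} $d$ if $\E|Q|\le dr$. The matching literature asks for a bound on the maximum vertex degree of $Q$. This is a stronger requirement, since a hypergraph with edges of size at most $k$ and maximum degree $\Lambda$ has at most $k\Lambda r$ edges.

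Suppose all weights lie in $[0,1]$, and fix $A\subseteq E$. Theorem~\ref{thm:blm} applies to $Z=\opt(A\cap R)$ with $Z_e=\opt((A\cap R)\setminus\{e\})$. Indeed, $Z-Z_e$ is at most $w_e$ on a fixed optimal solution and is zero elsewhere. Markov's inequality then gives
\begin{equation}\label{eq:tail}
\Pr[\opt(A\cap R)\ge y]\le\exp\big((\ee^\gamma-1)\,\E[\opt(A\cap R)]-\gamma y\big)\qquad\text{for all }\gamma\ge0.
\end{equation}

\subsection*{A Note on Computation}
The results of Sections~\ref{sec:main} and~\ref{sec:matching} are information theoretic, and we claim no bound on running time. The sparsifier of Section~\ref{sec:general} needs only the marginals of the optimum solution.

\section{Additive Optimization over Linear $k$-Parity Systems}\label{sec:main}

For a sufficiently large absolute constant $c$ and $\gamma\in(0,1]$, define
\[
D_k(\gamma)=\gamma^2\Big(\frac{ck}{\gamma^2}\ln\frac{2k}{\gamma}\Big)^k .
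\]

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $\eps\in(0,1)$. Every stochastic packing problem over a linear $k$-parity system, with arbitrary nonnegative weights, has a $(1-\eps)$-approximate sparsifier $Q$ with
\[
\E|Q|\le\frac Dp\cdot r\qquad\text{and}\qquad\E[w(Q)]\le\frac Dp\cdot\OPT,
\]
where $D=k^{O(k/\eps)}$. For unit weights one can take $D=D_k(\eps)$.
\end{theorem}

We first treat weights in $[0,1]$ with an additive error, and then reduce general weights to that case.

\subsection{Special Case: Bounded Weights}

Throughout this subsection the system is a linear $k$-parity system with weights in $[0,1]$. Our goal is the following lemma.

\begin{lemma}\label{lem:additive}
Let $J$ be a random feasible subset of $R$, jointly distributed with $R$ in any way, and let $n=\E|J|$. For every $\gamma\in(0,1]$ there is a sparsifier $Q$ with
\[
\E|Q|\le D_k(\gamma)\,\frac np\qquad\text{and}\qquad\E[\opt(Q\cap R)]\ge\E[w(J)]-\gamma n.
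\]
\end{lemma}

Fix integers $m\ge2$ and $h\ge1$, and set
\begin{equation}\label{eq:params}
L=(\ee h)^k,\qquad s=\lceil2\log_2(4L)\rceil,\qquad\Delta=2sL/p.
\end{equation}
Then $s\ge7$, so $2^{s/2}\ge s$. Also $2^{s/2}\ge4L$, and hence $2^s\ge4sL$.

Enumerate $E=\{e_1,e_2,\dots\}$. Write $S'\succ S$ if the pair $(w(S'),\sum_{e_i\in S'}2^i)$ is lexicographically larger than the corresponding pair for $S$. This is a strict total order on sets. If $T'\succ T$ and $B$ is disjoint from both, then $T'\cup B\succ T\cup B$.

\begin{definition}
An $m$-element set $T$ is \emph{undominated in} $A\subseteq E$ if it has a \emph{witness}: a set $B\subseteq E$ with $|B|\le(h-1)m$ such that $T$ fits $B$, and no $m$-element set $T'\subseteq A$ with $T'\succ T$ fits $B$.
\end{definition}

The witness need not lie in $A$. This is what makes the property monotone in $A$.

\begin{lemma}\label{lem:undom}
For every $A\subseteq E$:
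\begin{enumerate}
\item A set undominated in $A$ is undominated in every subset of $A$.
\item If $J$ is the $\succ$-largest feasible subset of $A$ of size at most $hm$, then every $m$-subset of $J$ is undominated in $A$.
\item At most $L^m$ of the $m$-subsets of $A$ are undominated in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), keep the same witness. For (2), take $B=J\setminus T$. If an $m$-set $T'\subseteq A$ with $T'\succ T$ fit $B$, then $T'\cup B\succ J$ would be a feasible subset of $A$ of size $|J|$.

For (3), list these sets as $T_1\succ\dots\succ T_N$, with witnesses $B_1,\dots,B_N$. All $T_i$ and $B_i$ are feasible. The set $T_i$ fits $B_i$, and it does not fit $B_j$ for $j>i$. Theorem~\ref{thm:skew}, applied to the subspaces $U_{T_i}$ and $U_{B_i}$, gives $N\le\binom{khm}{km}\le(\ee h)^{km}$.
\end{proof}

For $x\in[0,1]$, let $R_x$ contain each element independently with probability $x$, and put
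\[
a_T(x)=\Pr[T\text{ is undominated in }R_x\cup T].
\]
For a family $\T$ of $m$-sets, let $\deg(S)$ be the number of members of $\T$ that contain $S$. Algorithm~\ref{alg:container} describes the basic sparsifier.

\begin{algorithm}[H]
\caption{Container sparsifier with parameters $m$ and $h$}\label{alg:container}
\begin{algorithmic}
\State Let $\T$ be the family of $m$-sets $T$ with $a_T(p/s)\ge2^{-m}$.
\For{all $S\subseteq E$ with $\deg(S)\ge1$}
\State Form the \emph{container} $Q(S)=S\cup\{e\notin S:\deg(S\cup\{e\})\ge\deg(S)/\Delta\}$.
\EndFor
\State \textbf{Output:} a container $Q$ maximizing $\E[\opt(Q\cap R)]$, or $\emptyset$ if there is none.
\end{algorithmic}
\end{algorithm}

We first show that $\T$ is small and yet captures the undominated subsets of $R$.

\begin{lemma}\label{lem:family}
We have $|\T|\le\Delta^m$. With probability at least $1-2^{-m}$, every $m$-subset of $R$ that is undominated in $R$ belongs to $\T$.
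\end{lemma}
\begin{proof}
The set $R_x\cup T$ is independent of the event $T\subseteq R_x$. So $T$ is contained in $R_x$ and undominated in it with probability $x^ma_T(x)$. By Lemma~\ref{lem:undom}(3),
\begin{equation}\label{eq:sum}
\sum_{|T|=m}(p/s)^m\,a_T(p/s)\le L^m .
\end{equation}
Hence $|\T|\le(2sL/p)^m=\Delta^m$.

The union of $s$ independent copies of $R_{p/s}$ contains each element independently with probability at most $p$, so it can be coupled to be a subset of $R$. By Lemma~\ref{lem:undom}(1), $a_T(p)\le a_T(p/s)^s$. For $T\notin\T$ this is at most $2^{-m(s-1)}a_T(p/s)$. By~\eqref{eq:sum}, the failure probability is at most
\[
\sum_{T\notin\T}p^ma_T(p)\le2^{-m(s-1)}(sL)^m=\Big(\frac{2sL}{2^s}\Big)^m\le2^{-m}.\qedhere
\]
\end{proof}

The next lemma passes from the pieces of a solution to the whole solution.

\begin{lemma}\label{lem:container}
Every container has at most $2m\Delta$ elements. If $|J|\ge m$ and every $m$-subset of $J$ belongs to $\T$, then there are $T\in\T$ and $S\subseteq T$ with $T\subseteq J\subseteq Q(S)$.
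\end{lemma}
\begin{proof}
We have $\sum_{e\notin S}\deg(S\cup\{e\})=(m-|S|)\deg(S)$. Therefore $|Q(S)|\le m+m\Delta\le2m\Delta$.

Every subset of $J$ with at most $m$ elements extends to an $m$-subset of $J$, so it has positive degree. Start with $S_0=\emptyset$. While $i<m$ and $J\not\subseteq Q(S_i)$, obtain $S_{i+1}$ by adding to $S_i$ an element of $J\setminus Q(S_i)$. Each step gives $\deg(S_{i+1})<\deg(S_i)/\Delta$. After $m$ steps we would have $1=\deg(S_m)<|\T|/\Delta^m\le1$, which is impossible. So $J\subseteq Q(S_i)$ for some $i<m$. Take $S=S_i$, and let $T$ be any $m$-subset of $J$ containing it.
\end{proof}

We can now analyze the algorithm. There are about $p^{-m}$ containers, but each is relevant only when $m$ specified elements are active. These two factors cancel, so the error below does not depend on $p$.

\begin{proposition}\label{prop:finite}
Suppose that with probability at least $3/4$, the set $R$ contains a feasible set of size at most $hm$ and weight at least $x$. Then the output $Q$ of Algorithm~\ref{alg:container} satisfies $|Q|\le4msL/p$ and, for every $\gamma\in(0,1]$,
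\[
\E[\opt(Q\cap R)]\ge(1-\gamma/2)\,x-ms/\gamma .
\]
\end{proposition}
\begin{proof}
The size bound is in Lemma~\ref{lem:container}. The second claim is trivial if $x\le m$, so assume $x>m$. Let $\mu=\E[\opt(Q\cap R)]$, and let $J$ be the $\succ$-largest feasible subset of $R$ of size at most $hm$.

By the hypothesis and Lemmas~\ref{lem:undom}(2) and~\ref{lem:family}, with probability at least $3/4-2^{-m}\ge1/2$ we have $w(J)\ge x$ and every $m$-subset of $J$ is in $\T$. In that case $|J|>m$, since weights are at most $1$. Lemma~\ref{lem:container} then gives $T\in\T$ and $S\subseteq T$ such that
\[
T\subseteq R\qquad\text{and}\qquad\opt\big((Q(S)\setminus T)\cap R\big)\ge x-m .
\]
For a fixed pair $(S,T)$ these two events are independent, and the expectation of the second optimum is at most $\mu$. There are at most $(2\Delta)^m$ pairs. By~\eqref{eq:tail} and a union bound,
\[
\tfrac12\le(2\Delta)^m\,p^m\exp\big((\ee^\gamma-1)\mu-\gamma(x-m)\big).
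\]
Since $2\Delta p=4sL\le2^s$ and $s\ge7$, taking logarithms gives
\[
(\ee^\gamma-1)\mu\ge\gamma x-m-ms\ln2-\ln2\ge\gamma x-ms .
\]
The claim follows from $\gamma/(\ee^\gamma-1)\ge1-\gamma/2$ and $\ee^\gamma-1\ge\gamma$.
\end{proof}

Proposition~\ref{prop:finite} needs a good solution to exist with high probability. We arrange this by running the algorithm on many copies of the instance.

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
We may assume $n>0$. Let $v=\E[w(J)]\le n$. Take $h=\lceil c_0k\gamma^{-2}\ln(2k/\gamma)\rceil$ for an absolute constant $c_0$. By~\eqref{eq:params}, $s\le2k\log_2(\ee h)+5$. So a sufficiently large $c_0$ ensures $s/h\le\gamma^2/8$.

Consider the direct sum of $t$ copies of the instance, with an independent copy of $(R,J)$ in each, and let $m=\lceil2tn/h\rceil$. For large $t$ we have $2\le m\le3tn/h$. By the law of large numbers, for large $t$ the following holds with probability at least $3/4$: the union of the copies of $J$ has size at most $2tn\le hm$ and weight at least $x=t(v-\gamma n/8)$. Proposition~\ref{prop:finite} gives a set $Q^*$ in the direct sum with
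\[
|Q^*|\le\frac{12\,tn\,s\,(\ee h)^k}{hp}\le\frac32\gamma^2(\ee h)^k\,\frac{tn}p\le D_k(\gamma)\,\frac{tn}{p}.
\]
The expected optimum of its active part is at least
\[
(1-\gamma/2)\,t\,(v-\gamma n/8)-\frac{3tns}{h\gamma}\ \ge\ t\Big(v-\frac{\gamma v}2-\frac{\gamma n}8-\frac{3\gamma n}8\Big)\ \ge\ t(v-\gamma n).
\]
Both the size and the optimum add up over the copies. Let $Q$ be the part of $Q^*$ in a uniformly random copy.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $J$ be an optimum solution in $R$. For unit weights, apply Lemma~\ref{lem:additive} with $\gamma=\eps$ and note that $n=\OPT\le r$.

For general weights we use shifted weight classes, a standard device (see, e.g.,~\cite{GP}). Delete the elements of weight zero. Set $W=(\ee k)^{2/\eps}$ and $\gamma=\eps/(2W)$. For $\theta\in[0,1)$ and $j\in\mathbb Z$, define
\[
b_j=W^{j+\theta},\qquad E_j=\{e:b_j\le w_e<b_{j+1}\},\qquad w'_e=\max\{0,\,w_e-kb_j\}\quad\text{for }e\in E_j.
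\]
If $\theta$ is uniformly random, then for each element $e$ the quantity $\ln(w_e/b_j)$, where $E_j$ is its class, is uniform on $[0,\ln W)$. Thus
\[
\E_\theta[w_e-w'_e]=\frac{w_e}{\ln W}\int_0^{\ln W}\min\{1,k\ee^{-u}\}\,du\le\frac{1+\ln k}{\ln W}\,w_e=\frac\eps2\,w_e .
\]
We can therefore fix $\theta$ so that $\E[w'(J)]\ge(1-\eps/2)\OPT$.

Let $n_j=\E|J\cap E_j|$. Then $\sum_jn_j\le r$ and $\sum_jb_{j+1}n_j\le W\cdot\OPT$. For each nonempty class, apply Lemma~\ref{lem:additive} to the random set $J\cap E_j$, with weights $w'_e/b_{j+1}$ on $E_j$ and zero elsewhere. After discarding elements outside $E_j$, we obtain $Q_j\subseteq E_j$ with
\[
\E|Q_j|\le D_k(\gamma)\,n_j/p\qquad\text{and}\qquad\E[w'(I_j)]\ge\E[w'(J\cap E_j)]-\gamma b_{j+1}n_j .
\]
Here $I_j$ is a feasible subset of $Q_j\cap R$ maximizing $w'$, chosen to have no element with $w'_e=0$.

Let $Q=\bigcup_jQ_j$. Then $\E|Q|\le D_k(\gamma)r/p$ and $\E[w(Q)]\le WD_k(\gamma)\OPT/p$. Since $1/\gamma=k^{O(1/\eps)}$, both size bounds hold with $D=WD_k(\gamma)=k^{O(k/\eps)}$.

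It remains to merge the sets $I_j$. Insert them in increasing order of $j$, using Lemma~\ref{lem:exchange}. Inserting $I_j$ evicts at most $k|I_j|$ elements, each of weight less than $b_j$. So the weight rises by at least $w(I_j)-kb_j|I_j|=w'(I_j)$. Therefore
\[
\E[\opt(Q\cap R)]\ge\sum_j\E[w'(I_j)]\ge(1-\eps/2)\OPT-\gamma W\cdot\OPT=(1-\eps)\OPT. \tag*{\qed}
\]

\section{Improved Sparsifier for Stochastic Weighted Matching}\label{sec:matching}

In this section we bound the maximum degree and, for graphs, make the dependence on $\eps$ polynomial.

\begin{theorem}\label{thm:matching}
For every weighted graph, $p\in(0,1]$ and $\eps\in(0,1)$, there is a subgraph $Q$ of maximum degree $O\big(\eps^{-9}\log^2(2/\eps)/p\big)$ with $\E[\opt(Q\cap R)]\ge(1-\eps)\OPT$.
\end{theorem}

We start by showing that a bound on total weight can be turned into a bound on maximum degree.

\begin{lemma}\label{lem:prune}
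Let $Q$ be a set of weighted hyperedges of size at most $k$, and let $\Lambda\ge1$ be an integer. There is $Q'\subseteq Q$ of maximum degree at most $\Lambda$ such that $\opt(Q'\cap A)\ge\opt(Q\cap A)-k\,w(Q)/\Lambda$ for every edge set $A$.
\end{lemma}
\begin{proof}
Let $Q_v$ be the set of edges of $Q$ at vertex $v$. Keep an edge if it is among the $\Lambda$ heaviest edges of $Q_v$ for each of its vertices $v$, with ties broken by a fixed order. An edge discarded because of $v$ has weight at most $w(Q_v)/\Lambda$. A matching has at most one edge at each vertex, so it loses at most $\sum_vw(Q_v)/\Lambda\le k\,w(Q)/\Lambda$.
\end{proof}

\begin{corollary}
Weighted matching in hypergraphs with edges of size at most $k$ has a $(1-\eps)$-approximate sparsifier of maximum degree $k^{O(k/\eps)}/p$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps/2$, and then Lemma~\ref{lem:prune} with $\Lambda=\lceil2kD/(\eps p)\rceil$.
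\end{proof}

For graphs we can replace the wide weight classes of Section~\ref{sec:main} by narrow overlapping windows. Delete the edges of weight zero, and call $\lfloor\log_2w_e\rfloor$ the \emph{level} of $e$. Fix an integer $\ell\ge1$, and let $F_i$ be the set of edges with level in $[i-\ell,i+\ell]$. Let $\nu_i$ be the largest size of a matching in $R$ whose edges all have level at least $i$. Then
\begin{equation}\label{eq:nu}
\sum_{i\in\mathbb Z}2^i\nu_i\le4\opt(R).
\end{equation}
To see this, build a matching in $R$ greedily by decreasing weight. For each $i$ it has at least $\nu_i/2$ edges of level at least $i$. Moreover, for each edge $e$, the sum of $2^i$ over all $i$ up to the level of $e$ is at most $2w_e$.

The next lemma is a version of the matching composition lemma of Bernstein et al.~\cite{BCD}. We include a proof of the form we need.

\begin{lemma}\label{lem:compose}
For each level $i$ that occurs in the graph, let $Q_i\subseteq F_i$. Let $Q=\bigcup_iQ_i$. For every $R$,
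\[
\opt(R)-\opt(Q\cap R)\le16\cdot2^{-\ell}\opt(R)+\sum_i\big(\opt(F_i\cap R)-\opt(Q_i\cap R)\big).
\]
\end{lemma}
\begin{proof}
Start with an optimum matching $M$ in $R$, and process the levels one at a time. At level $i$, let $N$ be an optimum matching in $Q_i\cap R$. We replace $M$ by a matching inside $M\cup N$ whose edges of level $i$ all lie in $N$. Only edges of $Q$ are ever added, so the final matching lies in $Q\cap R$.

The components of $M\triangle N$ are paths and cycles. Call an edge of $M\setminus N$ \emph{central} if it has level $i$, \emph{heavy} if its level exceeds $i+\ell$, and \emph{light} if its level is below $i-\ell$. We mark edges by two rules.
\begin{itemize}
\item From each heavy edge, walk along its component in each direction and mark the first edge of $M$ of level at most $i$, if there is one.
\item From each central edge, walk in each direction and mark the first light edge, if there is one.
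\end{itemize}
Let $M^-$ be $M$ without the marked edges. Then
\begin{equation}\label{eq:cut}
w(M)-w(M^-)\le2\cdot2^{i+1}\nu_{i+\ell+1}+2\cdot2^{i-\ell}\nu_i .
\end{equation}

Let $K$ be the union of the components of $M^-\triangle N$ that contain a central edge. Any path in $M\triangle N$ from a heavy edge to a central edge contains a marked edge, and so does any path from a central edge to a light edge. Hence $K$ has no heavy or light edge, that is, $K\subseteq F_i$. So $N\triangle K$ is a matching in $F_i\cap R$, which gives
\[
w(K\cap M^-)-w(K\cap N)\le\opt(F_i\cap R)-w(N).
\]
Replace $M$ by the matching $M^-\triangle K$, which has no central edge. The loss is at most the right side of~\eqref{eq:cut} plus $\opt(F_i\cap R)-\opt(Q_i\cap R)$. By~\eqref{eq:nu}, each of the two terms in~\eqref{eq:cut} sums over $i$ to at most $8\cdot2^{-\ell}\opt(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
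Set $\ell=\lceil\log_2(48/\eps)\rceil$, $H=8\cdot4^\ell=O(\eps^{-2})$ and $\gamma=\eps/(3H)$. For each level $i$, apply Lemma~\ref{lem:additive} with $k=2$ to the graph $F_i$, with weights divided by $2^{i+\ell+1}$ and with $J$ an optimum matching in $F_i\cap R$. Call the resulting sparsifier $Q_i$. The expected size $n_i$ of this matching is at most $\E[\nu_{i-\ell}]$, so~\eqref{eq:nu} gives
\[
\sum_i2^{i+\ell+1}n_i\le H\cdot\OPT .
\]
By Lemma~\ref{lem:compose}, the set $Q=\bigcup_iQ_i$ loses at most $(16\cdot2^{-\ell}+\gamma H)\OPT\le\frac23\eps\OPT$ in expectation. Also $\E[w(Q)]\le HD_2(\gamma)\OPT/p$.

Now apply Lemma~\ref{lem:prune} with $\Lambda=\lceil6HD_2(\gamma)/(\eps p)\rceil$, which loses at most $\frac13\eps\OPT$ more in expectation. Since $D_2(\gamma)=O(\eps^{-6}\log^2(2/\eps))$, we have $\Lambda=O(\eps^{-9}\log^2(2/\eps)/p)$. The degree bound holds for every outcome of the random choices, so we may fix the best outcome.
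\end{proof}

\section{Additive Optimization over the Intersection of $k$ Arbitrary Matroids}\label{sec:general}

We now drop representability. Let $\I$ consist of the common independent sets of matroids $\M_1,\dots,\M_k$. Fix a rule that selects an optimum solution in each active set, and let $q_e$ be the probability that $e$ is selected. Algorithm~\ref{alg:over} is the generic sparsifier of~\cite{DKP} with its sampling rate multiplied by $1/\eps$.

\begin{algorithm}[H]
\caption{Sparsifier for the intersection of $k$ matroids}\label{alg:over}
\begin{algorithmic}
\State Put each $e\in E$ into $Q$ independently with probability $\min\{1,\,q_e/(\eps p)\}$.
\State \textbf{Output:} $Q$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:general}
For every $\eps\in(0,1]$, Algorithm~\ref{alg:over} is a $\frac1{k+\eps}$-approximate sparsifier of degree $\frac1{\eps p}$.
\end{theorem}

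Following~\cite{BFHR}, we split the elements into crucial and non-crucial ones. We run the greedy algorithm on the non-crucial elements alone, and then merge its output with the crucial part of an optimum solution. The following lemma performs the merge.

\begin{lemma}\label{lem:merge}
Let $G$ and $P\cup K$ belong to $\I$, with $P$ disjoint from $G\cup K$. Suppose each $e\in K$ is spanned, in at least one of the matroids, by the elements of $G$ of weight at least $w_e$. Then
\[
w(P)+w(K)\le\opt(P\cup G)+(k-1)\,w(G).
\]
\end{lemma}
\begin{proof}
Partition $K$ into $K_1,\dots,K_k$ according to a matroid in which the element is spanned. In $\M_i$, extend $P$ greedily by elements of $G$ in order of decreasing weight, and let $Y_i\subseteq G$ be the elements added. Write $X^t$ for the elements of a set $X$ with weight at least $t$. For every $t>0$,
\[
|Y_i^t|=\rank_i(P\cup G^t)-|P|\ge\rank_i(P\cup K_i^t)-|P|=|K_i^t| .
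\]
Integrating over $t$ gives $w(Y_i)\ge w(K_i)$. The set $P\cup\bigcap_iY_i$ is feasible, and its weight is at least
\[
w(P)+w(G)-\sum_i\big(w(G)-w(Y_i)\big)\ge w(P)+w(K)-(k-1)\,w(G).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The degree bound follows from $\sum_eq_e\le r$. Let $C=\{e:q_e\ge\eps p\}$ and $N=E\setminus C$. Then $C\subseteq Q$, and $A=Q\cap R\cap N$ contains each $e\in N$ independently with probability $q_e/\eps$.

Fix an order of $N$ by decreasing weight, and let $G$ be the greedy solution on $A$ in this order. Call $e\in N$ \emph{free} if it can be feasibly added to the elements of $G$ that precede it. This event depends only on the elements of $A$ preceding $e$, and $e\in G$ exactly when $e$ is free and $e\in A$. As in the sampling lemma of~\cite{KKT}, it follows that
\begin{equation}\label{eq:free}
\sum_{e\in N}w_eq_e\Pr[e\text{ is free}]=\eps\,\E[w(G)].
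\end{equation}

Let $R'$ agree with $R$ on $C$ and be freshly sampled on $N$. Let $J$ be the selected optimum solution in $R'$. Then $J$ has marginals $q_e$ and is independent of $A$. By~\eqref{eq:free}, the free elements of $J\cap N$ have expected weight $\eps\,\E[w(G)]$.

Let $K$ consist of the other elements of $J\cap N$, and let $P=J\cap C$. Each element of $K$ is spanned in some matroid by the elements of $G$ that precede it, so Lemma~\ref{lem:merge} applies. Since $P\cup G\subseteq Q\cap R$,
\[
\OPT=\E[w(J)]\le\E[\opt(Q\cap R)]+(k-1+\eps)\,\E[w(G)]\le(k+\eps)\,\E[\opt(Q\cap R)].\qedhere
\]
\end{proof}

\section{Impossibility Results}

We first show that the exponent of $1/\eps$ in Theorem~\ref{thm:main} must grow linearly with $k$. The construction extends Behnezhad's $\Omega(1/(\eps p))$ lower bound for graphs~\cite{Beh}.

\begin{proposition}
Let $k\ge2$, $p\le1/2$ and $\eps<1/(6k)$. There is an unweighted $k$-uniform hypergraph in which every $(1-\eps)$-approximate matching sparsifier has degree at least $(6k)^{-k}\eps^{-(k-1)}/p$.
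\end{proposition}
\begin{proof}
Take $n$ core vertices, with every $k$ of them forming a core edge. Give each core vertex $t$ private edges, each consisting of that vertex and $k-1$ new ones. Choose $t\ge1$ so that $a=(1-p)^t\in[3k\eps,6k\eps]$. The rank is $n$. Call a core vertex \emph{stranded} if none of its private edges is active, which happens independently with probability $a$.

By a union bound, with probability $1-o(1)$ as $n\to\infty$, every set of at least $n^{2/3}$ core vertices contains an active core edge. So all but $o(n)$ stranded vertices can be matched among themselves. Hence
\[
\OPT\ge(1-a)n+an/k-o(n)\ge(1-a)n+3\eps n-o(n).
\]
Every active edge either contains a core vertex that is not stranded, or is a core edge on stranded vertices. Thus $\E[\opt(Q\cap R)]\le(1-a)n+pa^k\,\E|Q|$. Since $\OPT\le n$, ratio $1-\eps$ forces $pa^k\,\E|Q|\ge\eps n$ for large $n$.
\end{proof}

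A downward-closed family is \emph{$k$-extendible}~\cite{Mes} if the following holds. Whenever $A\subseteq B$ are feasible, $e\notin B$, and $A\cup\{e\}$ is feasible, there is $Z\subseteq B\setminus A$ with $|Z|\le k$ such that $(B\setminus Z)\cup\{e\}$ is feasible. Intersections of $k$ matroids have this property. The next example, a variant of one in~\cite{DKP}, shows that the property alone is far from sufficient.

\begin{proposition}
Fix $k\ge2$, $p\in(0,1)$, $\delta>0$ and $d$. There is an unweighted $k$-extendible system with no $(1/k+p+\delta)$-approximate sparsifier of degree $d$.
\end{proposition}
\begin{proof}
Take $\lceil rp^{-r}\rceil$ disjoint blocks $B_i$ of size $r$. Declare $S$ feasible if $|S\cap B_i|+k|S\setminus B_i|\le r$ for some $i$. The rank is $r$. Adding an element raises this expression by at most $k$, and removing any $k$ elements lowers it by at least $k$. So the system is $k$-extendible: take $Z$ to be any $k$ elements of $B\setminus A$, or all of $B\setminus A$ if it is smaller.

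Some block is entirely active with probability at least $1-\ee^{-r}$, so $\OPT=(1-o(1))r$ as $r\to\infty$. On the other hand, a feasible set $S$ has size at most $r/k+\max_i|S\cap B_i|$, and $Q$ meets at most $|Q|$ blocks. By Hoeffding's and Jensen's inequalities, $\E|Q|\le dr$ implies
\[
\E[\opt(Q\cap R)]\le r/k+pr+\sqrt{\tfrac r2\ln(1+dr)}=(1/k+p+o(1))\,r.\qedhere
\]
\end{proof}

\section{Open Questions}
\begin{itemize}
\item Does Theorem~\ref{thm:main} hold for the intersection of arbitrary matroids? This is open even for $k=2$. Apart from the exchange property, we used linearity only for the count in Lemma~\ref{lem:undom}(3).
\item Can sparsifiers with the guarantees of Theorems~\ref{thm:main} and~\ref{thm:matching} be computed in polynomial time for $k=2$, where the underlying optimization problem is tractable?
\item For unit weights, the optimal exponent of $1/\eps$ lies between $k-1$ and $2(k-1)$. What is it? For general weights and $k\ge3$, is a polynomial dependence on $1/\eps$ possible?
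\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{ETH} After ETH: Canonical sparsification for set packing and covering. arXiv:2612.10660, 2026.
\bibitem{ABGR} A. Azarmehr, S. Behnezhad, A. Ghafari, R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025.
\bibitem{BMS} J. Balogh, R. Morris, W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28, 2015.
\bibitem{Beh} S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
\bibitem{BD} S. Behnezhad, M. Derakhshan. Stochastic weighted matching: $(1-\eps)$ approximation. FOCS 2020.
\bibitem{BDH} S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: $(1-\eps)$ approximation. STOC 2020.
\bibitem{BFHR} S. Behnezhad, A. Farhadi, M. Hajiaghayi, N. Reyhani. Stochastic matching with few queries: New algorithms and tools. SODA 2019.
\bibitem{BCD} A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.
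\bibitem{Blum} A. Blum, J. Dickerson, N. Haghtalab, A. Procaccia, T. Sandholm, A. Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. EC 2015.
\bibitem{BT} B. Bollob\'as, A. Thomason. Threshold functions. \emph{Combinatorica} 7, 1987.
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart. A sharp concentration inequality with applications. \emph{Random Structures Algorithms} 16, 2000.
\bibitem{vdB} J. van den Brand, I. L. G{\o}rtz, C. Pabbaraju, D. Panigrahi, C. Stein, M. Stouras, O. Svensson, A. Vakilian. An optimal algorithm for stochastic vertex cover. STOC 2026; arXiv:2603.27795.
\bibitem{DS} M. Derakhshan, M. Saneian. Query efficient weighted stochastic matching. ICALP 2025.
\bibitem{DKL} S. Dughmi, Y. H. Kalayci, X. Liu. Near-optimal sparsifiers for stochastic knapsack and assignment problems. arXiv:2512.01240, 2025.
\bibitem{DKP} S. Dughmi, Y. H. Kalayci, N. Patel. On sparsification of stochastic packing problems. ICALP 2023; arXiv:2211.07829.
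\bibitem{FLPS} F. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh. Efficient computation of representative families with applications in parameterized and exact algorithms. \emph{J. ACM} 63, 2016.
\bibitem{Fra} P. Frankl. An extremal problem for two families of sets. \emph{European J. Combin.} 3, 1982.
\bibitem{GV} M. Goemans, J. Vondr\'ak. Covering minimum spanning trees of random subgraphs. \emph{Random Structures Algorithms} 29, 2006.
\bibitem{GP} M. Gupta, R. Peng. Fully dynamic $(1+\eps)$-approximate matchings. FOCS 2013.
\bibitem{KKT} D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{J. ACM} 42, 1995.
\bibitem{Lov} L. Lov\'asz. Flats in matroids and geometric graphs. In \emph{Combinatorial Surveys}, Academic Press, 1977.
\bibitem{MNV} C. MacRury, P. Nuti, J. Vondr\'ak. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939, 2026.
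\bibitem{Mes} J. Mestre. Greedy in approximation algorithms. ESA 2006.
\bibitem{ST} D. Saxton, A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201, 2015.
\end{thebibliography}

\end{document}
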